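\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DkS}{\textup{D$k$S}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{A PTAS for Densest $k$-Subgraph on Chordal Graphs, String Graphs\\ and All Induced-Minor-Free Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph and a budget $k$, Densest $k$-Subgraph asks for $k$ vertices that induce as many edges as possible. Corneil and Perl proved in 1984 that the problem is NP-hard on chordal graphs. Liazi, Milis and Zissimopoulos gave a $1/3$-approximation for this class in 2008, and Nonner gave a polynomial-time approximation scheme (PTAS) for the subclass of interval graphs. Whether chordal graphs admit a PTAS remained open, as did the same question for disk graphs. We give a deterministic PTAS on every class of graphs that excludes an induced minor. This covers chordal graphs, graphs without long induced paths or cycles, and string graphs, hence also disk, segment, circle and permutation graphs, and it needs no representation. Under a standard complexity assumption, a class closed under induced minors therefore admits a PTAS exactly when it is not the class of all graphs. The main step is to cover almost all non-edges of a vertex-weighted graph by constantly many anticomplete pairs, unless the graph contains a heavy near-clique. Counting the vertices of an optimal solution in these pairs leaves only constantly many candidates for each of the $O(\log n)$ steps of a multiplicative weights process, so all its runs can be enumerated in polynomial time. The scheme also applies to intersection graphs of balls in any fixed dimension. On chordal graphs we obtain the running time $n^{\mathrm{poly}(1/\eps)}$ and rule out an efficient PTAS unless $\mathrm{FPT}=\mathrm{W}[1]$.
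\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a graph in which we look for a tightly connected group of vertices. A vertex set with the largest ratio of edges to vertices can be found by minimum cuts~\cite{goldberg}, but there is no control over its size. We study the problem in which the size is prescribed. Formally, the input is a simple graph $G=(V,E)$ with $n$ vertices and $m$ edges, and an integer $k\le n$. For $S\subseteq V$, let $e(S)$ be the number of edges of $G[S]$. \emph{Densest $k$-Subgraph} (\DkS) asks for a set $S$ of $k$ vertices that maximizes $e(S)$. We denote the maximum by $\OPT$.

On general graphs, \DkS{} has no polynomial-time approximation scheme (PTAS) unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{BPTIME}(2^{n^\delta})$~\cite{khot}. This has directed attention to structured inputs, above all to intersection graphs. There the problem asks, for instance, for $k$ transmission ranges or $k$ trajectories with the largest number of overlapping pairs.

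Corneil and Perl~\cite{corneil-perl} proved that \DkS{} is NP-hard on chordal graphs. Liazi, Milis and Zissimopoulos~\cite{lmz} gave a $1/3$-approximation for them, and to our knowledge this ratio has not been improved. Approximation schemes were found for subclasses, among them stars of cliques~\cite{lmpz} and interval graphs~\cite{nonner}. In the plane the situation is similar: Chen, Fleischer and Li~\cite{cfl} gave a PTAS for unit disk graphs, but only a constant ratio for disks of arbitrary radii. For both chordal graphs and disk graphs, the existence of a PTAS was open.

We answer both questions with a single algorithm, which works whenever some induced minor is excluded.

\subsection{Our results}\label{sec:results}

A graph $H$ is an \emph{induced minor} of $G$ if it arises from $G$ by deleting vertices and contracting edges. Otherwise $G$ is \emph{$H$-induced-minor-free}.

\begin{theorem}\label{thm:ptas}
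For every graph $H$, there is a deterministic PTAS for \DkS{} on $H$-induced-minor-free graphs.
\end{theorem}

Chordal graphs are the case $H=C_4$. The choices $H=C_t$ and $H=P_t$ give the graphs without long induced cycles and paths. String graphs, the intersection graphs of curves in the plane, exclude the graph obtained from $K_5$ by subdividing every edge once (see~\cite{drsw}). They include disk, segment, rectangle, circle, permutation and cocomparability graphs. For string graphs in general we know of no earlier constant ratio. The algorithm receives only the graph and never exceeds the budget.

Every class that is closed under induced minors and misses some graph $H$ is $H$-induced-minor-free. So \Cref{thm:ptas} yields a dichotomy under the assumption of~\cite{khot}: such a class admits a PTAS for \DkS{} if and only if it is not the class of all graphs.

The exponent of the running time in \Cref{thm:ptas} grows very quickly with $1/\eps$. For chordal graphs we determine the right growth up to a polynomial.

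\begin{theorem}\label{thm:chordal}
The following hold for \DkS{} on chordal graphs.
\begin{enumerate}[(a)]
\item A $(1-\eps)$-approximation can be computed deterministically in time $n^{\mathrm{poly}(1/\eps)}$.
\item For no computable function $g$ can it be computed in time $g(1/\eps)\,n^{O(1)}$, unless $\mathrm{FPT}=\mathrm{W}[1]$, or in time $g(1/\eps)\,n^{o(\eps^{-1/6})}$, unless the Exponential Time Hypothesis (ETH) fails.
\end{enumerate}
\end{theorem}

The proof of \Cref{thm:ptas} uses two properties of the class: sparse members have small separators, and vertices may be replaced by cliques (\Cref{thm:general}). Some classes that exclude no induced minor have these properties too.

\begin{theorem}\label{thm:balls}
For every fixed $d$, there is a deterministic PTAS for \DkS{} on intersection graphs of closed balls in $\mathbb{R}^d$, given by rational centers and radii.
\end{theorem}

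\subsection{Technical overview}\label{sec:overview}

\paragraph*{Layers and pieces.}
Repeatedly add to the solution a \emph{layer}, a set that gains the most edges per vertex. The first layer that does not fit into the budget gains, say, $\lambda$ edges per vertex, and none of its subsets gains more. Separators cover it by pieces of $O_\eps(\lambda)$ vertices that hardly overlap. If $\lambda$ is much smaller than $k$, the best pieces fill the remaining budget with almost no loss. Otherwise the same pieces show that $\OPT=\Omega_\eps(k^2)$ (\Cref{lem:reduction}). It then suffices to find a solution with an additive error of $\eps' k^2$ for a suitable constant $\eps'$.

\paragraph*{Why the dense case is hard.}
The solution is now dense, but it may be a tiny part of the graph. A sample from the optimal solution estimates how many neighbours a vertex has in it. For this to work at all $n$ vertices the sample needs logarithmic size, and guessing it takes quasi-polynomial time. On general graphs, quasi-polynomial time is necessary under ETH~\cite{bkrw}. Bounded VC-dimension would allow smaller samples, but already chordal graphs have unbounded VC-dimension, since the edges between a clique and an independent set are arbitrary.

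\paragraph*{Non-edges as rectangles.}
We replace vertex sets by probability distributions with entries at most $1/k$, and minimize the probability that two random vertices form a non-edge. We show that every distribution $\mu$ has one of two properties (\Cref{thm:cover}). Either a constant fraction of $\mu$ is nearly a clique, or almost all non-edges, as measured by $\mu$, are covered by constantly many rectangles $A\times B$ that contain no edge at all. It matters that the rectangles are exactly empty. An optimal solution can hide inside a nearly empty rectangle, but it must pay for every pair that it has in an empty one. Hence, if the optimum puts about the same mass as $\mu$ on every side of every rectangle, then $\mu$ is almost as good as the optimum.

\paragraph*{Learning the optimum from counters.}
If the masses differ on some side, a multiplicative update of $\mu$ on that side lowers the relative entropy from the optimum by a constant. This can happen only $O(\log n)$ times. We do not know which side to use, but there are only constantly many, so the tree of all update sequences has polynomial size (\Cref{lem:enumerate}). A near-clique is itself an almost optimal solution, unless it sits on vertices of weight $\Omega(1/k)$. There are only $O(k)$ such heavy vertices. For them a sample of constant size suffices (\Cref{lem:sample}), and it has to be renewed only constantly often.

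\paragraph*{Hardness.}
We attach to a central clique one large clique for every edge of an instance of $t$-Clique, as in the reduction of Corneil and Perl. A vertex is represented by a Hadamard codeword, which occupies a $1/O(t^2)$ fraction of the central clique. Needing $t+1$ vertices instead of $t$ then costs a fraction of the objective that depends on $t$ alone.

\subsection{Related work}\label{sec:related}

On general graphs, \DkS{} can be approximated within $n^{1/4+\eps}$~\cite{bccfv}, and ETH excludes almost polynomial ratios~\cite{manurangsi}. Arora, Karger and Karpinski~\cite{akk} gave a PTAS for dense graphs with $k=\Omega(n)$, and we use their exhaustive sampling for the heavy vertices. For arbitrary $k$, Barman~\cite{barman} achieved the additive error $\eps k^2$ in quasi-polynomial time.

Separators of size $O(\sqrt m)$ were stated for string graphs by Lee~\cite{lee} and for induced-minor-free graphs by Korhonen and Lokshtanov~\cite{kl}. These proofs shared a gap, which Davies, Rz\k{a}\.zewski, Spalding-Jamieson and Walczak~\cite{drsw} closed; we rely on their version. Induced-minor-free graphs have approximation schemes for vertex deletion problems~\cite{lpsxz} and, by Bonnet and Chang~\cite{bonnet-chang}, a quasi-polynomial scheme for Independent Set. The latter also combines separators with an entropy argument, in which every step conditions on one of the $n$ vertices. Maximum Clique, in contrast to \DkS, is APX-hard already for $H=2K_2$ (see~\cite{bonnet-chang}).

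Several of our tools are classical: greedy embedding~\cite{erdos-hajnal}, R\"odl's theorem~\cite{rodl}, divisions into pieces~\cite{frederickson}, and layers, which solve \DkS{} exactly for certain budgets~\cite{nka}. Multiplicative weights are a standard way to imitate an unknown distribution on a family of tests~\cite{ttv,hardt-rothblum}. Recursion on complete or anticomplete pairs of linear size was used to separate cliques from independent sets by polynomially many cuts~\cite{blt}. Semialgebraic graphs have partitions in which almost all pairs of parts are complete or anticomplete~\cite{fglnp}; \Cref{thm:cover} is a one-sided substitute for classes without such partitions. \Cref{sec:prelim,sec:cover,sec:additive,sec:ptas} develop the general scheme, \Cref{sec:classes} derives \Cref{thm:ptas,thm:balls}, and \Cref{sec:hardness,sec:fast} prove \Cref{thm:chordal}. The appendix constructs the separators for balls.

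\section{Preliminaries and separable classes}\label{sec:prelim}

This section introduces the fractional form of \DkS{} and the classes on which the scheme works.

\paragraph*{Conventions.}
We write $u\simeq v$ if the vertices $u$ and $v$ are equal or adjacent. Two sets $A,B$ are \emph{anticomplete} if $u\not\simeq v$ for all $u\in A$ and $v\in B$; in particular they are disjoint. Let $M(u,v)=1$ if $u\simeq v$ and $M(u,v)=0$ otherwise, and let $N(u,v)=1-M(u,v)$. Every matrix $J$ is extended to vectors by $J(x,y)=\sum_{u,v}x(u)y(v)J(u,v)$, and a vertex is identified with its unit vector.

For $x\in\mathbb{R}_{\ge0}^V$, a set $A$ and a function $g$ on $V$, put $x(A)=\sum_{v\in A}x(v)$ and $x(g)=\sum_vx(v)g(v)$. The vector $x_A$ equals $x$ on $A$ and $0$ elsewhere, and $x|A=x_A/x(A)$. Inequalities between vectors are entrywise. A \emph{distribution} is a nonnegative vector with $x(V)=1$; for distributions, $M(x,y)+N(x,y)=1$. All vectors that we compute are rational. We assume that $k\ge2$ and that $1/\eps$ is an integer.

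Fix an optimal solution, and let $\sigma$ be the uniform distribution on it. The \emph{excess} of a distribution $\mu$ is $\ex(\mu)=\sum_v\max\{0,\mu(v)-1/k\}$. The next lemma is an instance of pipage rounding~\cite{ageev-sviridenko}.

\begin{lemma}[rounding]\label{lem:round}
From a distribution $\mu$ one can compute in polynomial time a set $S(\mu)$ of $k$ vertices with
\[
e(S(\mu))\;\ge\;\OPT-\tfrac12k^2\bigl(N(\mu,\mu)-N(\sigma,\sigma)+2\ex(\mu)\bigr).
\]
\end{lemma}

\begin{proof}
As $k\le n$, we can move the excess to other vertices and obtain a distribution $x$ with entries at most $1/k$. We have $x\le\mu+z$ for some $z\ge0$ with $z(V)=\ex(\mu)$, so
$N(x,x)-N(\mu,\mu)=N(x-\mu,x)+N(\mu,x-\mu)\le2\ex(\mu)$.

If some entry of $x$ lies strictly between $0$ and $1/k$, then at least two do, say at $u$ and $v$. When mass $s$ is shifted from $u$ to $v$, the value $N(x,x)$ is a polynomial in $s$ with quadratic term $-2N(u,v)s^2$, and hence concave. So in one of the two directions we can shift until one of the two entries is $0$ or $1/k$, without a net increase of $N(x,x)$. After at most $n$ shifts, $x$ is uniform on a set $S$ of $k$ vertices. Then $N(x,x)=1-1/k-2e(S)/k^2$, and likewise $N(\sigma,\sigma)=1-1/k-2\,\OPT/k^2$.
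\end{proof}

\paragraph*{Blow-ups and separators.}
A graph $G^*$ is a \emph{blow-up} of $G$ if there is a map $\varphi:V(G^*)\to V(G)$ such that $u\simeq v$ exactly when $\varphi(u)\simeq\varphi(v)$. In other words, every vertex is replaced by a possibly empty clique of \emph{copies}. Induced subgraphs are blow-ups. If $G$ is given by geometric objects, the copies of a vertex inherit its object.

\begin{definition}[separable class]\label{def:separable}
A class $\cG$ is \emph{separable} if it is closed under blow-ups and, for some constants $C\ge1$ and $0<\gamma\le\frac12$, a deterministic polynomial-time algorithm partitions the vertices of every $G\in\cG$ with $n\ge2$ vertices and $m$ edges into sets $A,X,B$ such that $A$ and $B$ are anticomplete,
\[
|A|,|B|\le\tfrac23n\qquad\text{and}\qquad|X|\le Cn\,(m/n^2)^\gamma .
\]
\end{definition}

The bound $Cn^{1-2\gamma}m^\gamma$ is nondecreasing in $n$ and $m$, and equals $C\sqrt m$ for $\gamma=\frac12$. It suffices to find $X$ such that all components of $G-X$ have at most $2n/3$ vertices. Indeed, add components to $A$, largest first, until $|A|\ge n/3$ or none is left, and put the others into $B$.

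Until the end of \Cref{sec:ptas}, we fix a separable class $\cG$ and assume $G\in\cG$. All constants may depend on $\cG$. We also fix a bipartite graph $F\notin\cG$ with vertex set $\{1,\dots,f\}$. A large bipartite expander of bounded degree~\cite{hlw} will do: in \Cref{def:separable} it would have $|X|=o(n)$, so the smaller of $A$ and $B$ would be a set of linear size left by only $o(n)$ edges.

Let $\eta_0$ be a positive rational with $\eta_0\le(100C)^{-1/\gamma}$. Blow-ups let us separate two given distributions from each other.

\begin{lemma}[weighted separation]\label{lem:separate}
Let $\alpha,\beta$ be distributions such that $M(\alpha,\alpha)$, $M(\alpha,\beta)$ and $M(\beta,\beta)$ are at most $\eta_0$. Then anticomplete sets $A,B$ with $\alpha(A),\beta(B)\ge\frac15$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Put $\pi=0.9\alpha+0.1\beta$, so that $M(\pi,\pi)\le\eta_0$. Let $G^*$ be the blow-up with $\lfloor100n\pi(v)\rfloor$ copies of each $v$. It has $n^*\in[99n,100n]$ vertices and at most $(100n)^2\eta_0$ edges. \Cref{def:separable} gives a partition $A^*,X^*,B^*$ with $|X^*|\le100nC\eta_0^\gamma\le n$, and hence $|A^*|,|B^*|\ge n^*/3-n\ge32n$.

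The sets $A=\varphi(A^*)$ and $B=\varphi(B^*)$ are anticomplete, and $\pi(A),\pi(B)\ge0.32$. All copies of the vertices of $X=V\setminus(A\cup B)$ lie in $X^*$. Thus $100n\pi(X)\le|X^*|+n\le2n$, which gives $\beta(X)\le10\pi(X)\le0.2$. After exchanging $A$ and $B$ if necessary, $\beta(B)\ge0.4$. Finally, $\alpha(A)\ge\pi(A)-0.1\ge0.22$.
\end{proof}

\section{Covering the non-edges by rectangles}\label{sec:cover}

We now prove the structural result behind the algorithm. The rectangles are fractional: their sides are functions with values in $[0,1]$.

\begin{theorem}[near-clique or cover]\label{thm:cover}
For every $\eps>0$ there are $\delta>0$, an integer $r\ge1$ and a polynomial-time algorithm that, given $G\in\cG$ and a distribution $\mu$, returns one of the following:
\begin{enumerate}[(a)]
\item a distribution $\nu\le\mu/\delta$ with $N(\nu,\nu)\le\eps$;
\item functions $a_1,b_1,\dots,a_r,b_r:V\to[0,1]$ with
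\[
\sum_{i=1}^ra_i(u)b_i(v)\le N(u,v)\quad\text{for all }u,v\in V,\qquad\text{and}\qquad\sum_{i=1}^r\mu(a_i)\mu(b_i)\ge N(\mu,\mu)-\eps .
\]
\end{enumerate}
\end{theorem}

\subsection{Sparse and dense parts}

The two lemmas of this subsection are weighted, algorithmic forms of the greedy embedding argument of Erd\H{o}s and Hajnal~\cite{erdos-hajnal} and of R\"odl's theorem~\cite{rodl}; see also~\cite{fox-sudakov}.

\begin{lemma}[greedy embedding]\label{lem:embed}
Given $\eta\in(0,1)$ and distributions $\pi_1,\dots,\pi_f$, one can compute in polynomial time indices $i\ne j$ and sets $A,B$ with $\pi_i(B),\pi_j(A)\ge\eta^f/f$ such that $J(v,\pi_j|A)\le\eta$ for all $v\in B$. Here $J=M$ if $ij$ is an edge of $F$, and $J=N$ otherwise.
\end{lemma}

\begin{proof}
We try to choose $v_1,\dots,v_f$ such that, for $i\ne j$, we have $v_i\simeq v_j$ exactly when $ij$ is an edge of $F$. Before step $i$, every $j\ge i$ has a set $V_j$ of candidates with $\pi_j(V_j)\ge\eta^{i-1}$, all of which are in the required relation to $v_1,\dots,v_{i-1}$. Initially $V_j=V$.

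For $v\in V_i$ and $j>i$, let $V_j(v)$ consist of the $u\in V_j$ with $u\simeq v$ if $ij$ is an edge of $F$, and of those with $u\not\simeq v$ otherwise. Call $v$ \emph{bad for $j$} if $\pi_j(V_j(v))<\eta\,\pi_j(V_j)$. If some $v\in V_i$ is bad for no $j>i$, set $v_i=v$, replace every $V_j$ by $V_j(v)$, and continue.

Not all $f$ steps succeed, because $F$ would then be a blow-up of $G$ and belong to $\cG$. So in some step $i$, every vertex of $V_i$ is bad for some $j$. For one of these $j$, the set $B$ of vertices of $V_i$ that are bad for $j$ has $\pi_i(B)\ge\eta^{i-1}/f$. Take $A=V_j$.
\end{proof}

\begin{lemma}[sparse or dense]\label{lem:rodl}
For every $\xi\in(0,1)$ there are $c_0>0$ and a polynomial-time algorithm that, given a distribution $\alpha$, returns a distribution $\alpha'\le\alpha/c_0$ with $M(\alpha',\alpha')\le\xi$ or $N(\alpha',\alpha')\le\xi$.
\end{lemma}

\begin{proof}
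Let $\eta=\xi/2$, $s=\lceil2/\xi\rceil$, $c_0=(\eta^f/f)^{2s}$ and $B_0=V$. For $l=1,\dots,2s$, apply \Cref{lem:embed} with all $\pi_i$ equal to $\alpha|B_{l-1}$, and intersect the two sets with $B_{l-1}$. This gives $A_l,B_l\subseteq B_{l-1}$ with $\alpha(A_l),\alpha(B_l)\ge(\eta^f/f)^l$, and $J_l\in\{M,N\}$ with $J_l(v,\alpha|A_l)\le\eta$ for all $v\in B_l$. For $l'>l$ we have $A_{l'}\subseteq B_l$, and hence $J_l(\alpha|A_{l'},\alpha|A_l)\le\eta$.

Choose $s$ indices $l$ with the same matrix $J_l=J$, and let $\alpha'$ be the average of their distributions $\alpha|A_l$. Then $\alpha'\le\alpha/c_0$ and $J(\alpha',\alpha')\le1/s+\eta\le\xi$.
\end{proof}

\subsection{Finding one rectangle}

Because $F$ is bipartite, greedy embedding into two sparse distributions finds a nearly complete or nearly empty rectangle between them. A separator turns a nearly empty rectangle into an empty one.

\begin{lemma}[one rectangle]\label{lem:rectangle}
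For every $\eps>0$ there are $c\in(0,\frac12]$ and a polynomial-time algorithm that, given distributions $\alpha$ and $\beta$, returns one of the following:
\begin{enumerate}[(a)]
\item a distribution $\nu$ with $N(\nu,\nu)\le\eps$, and with $\nu\le\alpha/c$ or $\nu\le\beta/c$;
\item distributions $\hat\alpha\le\alpha/c$ and $\hat\beta\le\beta/c$ with $N(\hat\alpha,\hat\beta)\le\eps$ or $M(\hat\alpha,\hat\beta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=\min\{\eps,\eta_0\}<\frac12$, $c_1=\eta^f/f$ and $\xi=\eta c_1^2$. Take $c_0$ from \Cref{lem:rodl} and put $c=c_0c_1/5$. Apply that lemma to $\alpha$ and to $\beta$. If $N(\alpha',\alpha')\le\xi$ or $N(\beta',\beta')\le\xi$, we have outcome~(a). So assume $M(\alpha',\alpha'),M(\beta',\beta')\le\xi$.

Apply \Cref{lem:embed} with $\pi_i=\alpha'$ on one side of $F$ and $\pi_i=\beta'$ on the other. Suppose that the returned indices $i,j$ lie on the same side. Then $J=N$ and $\pi_i=\pi_j$, so
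\[
M(\pi_i,\pi_i)\;\ge\;\pi_i(A)\,\pi_i(B)\,M(\pi_i|B,\pi_i|A)\;\ge\;c_1^2(1-\eta)\;>\;\xi,
\]
a contradiction. Hence they lie on different sides. The distributions $\pi_i|B$ and $\pi_j|A$ are therefore, in some order, distributions $\alpha''\le\alpha'/c_1$ and $\beta''\le\beta'/c_1$ with $J(\alpha'',\beta'')\le\eta$.

If $J=N$, return $\alpha''$ and $\beta''$. If $J=M$, note that also $M(\alpha'',\alpha'')$ and $M(\beta'',\beta'')$ are at most $\xi/c_1^2=\eta$. \Cref{lem:separate} gives anticomplete sets $A',B'$ with $\alpha''(A'),\beta''(B')\ge\frac15$, and we return $\alpha''|A'$ and $\beta''|B'$.
\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of \Cref{thm:cover}]
Let $c$ be the constant of \Cref{lem:rectangle} for $\eps/2$. Choose $d\ge1$ with $(1-c^2)^d\le\eps/2$, and put $\delta=c^d$ and $r=2^d$. We maintain a representation of the matrix $\mu\mu^\top$ as a sum of \emph{terms} $xy^\top$ with $0\le x,y\le\mu$. The \emph{mass} of a term is $x(V)y(V)$, so the masses sum to $1$. Each term is open or closed, and initially $\mu\mu^\top$ is a single open term.

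In each of $d$ rounds we process all open terms. For a term $xy^\top$, apply \Cref{lem:rectangle} to $\alpha=x/x(V)$ and $\beta=y/y(V)$. In outcome~(b), put $\hat x=c\,x(V)\hat\alpha\le x$ and $\hat y=c\,y(V)\hat\beta\le y$, and split
\[
xy^\top\;=\;\hat x\hat y^\top+\hat x(y-\hat y)^\top+(x-\hat x)y^\top .
\]
The first new term is closed and the other two are open. Since $c\le1-c$, every term processed in round $j$ has $x(V),y(V)\ge c^{j-1}$. So if outcome~(a) ever occurs, then $\nu\le\mu/c^j\le\mu/\delta$, and we return $\nu$.

Otherwise we end with fewer than $2^d$ closed terms, and the open terms have total mass $(1-c^2)^d\le\eps/2$. Let $x_1y_1^\top,x_2y_2^\top,\dots$ be the closed terms with $M(x_i,y_i)=0$. Every other closed term has $N(x,y)\le\frac\eps2x(V)y(V)$. Summing $N(x,y)$ over all terms gives
\[
N(\mu,\mu)\;\le\;\sum_ix_i(V)y_i(V)+\eps .
\]
Define $a_i(v)=x_i(v)/\mu(v)$ and $b_i(v)=y_i(v)/\mu(v)$, with value $0$ where $\mu(v)=0$, and pad the list with zero functions. Then $\mu(a_i)\mu(b_i)=x_i(V)y_i(V)$, which proves the second inequality of~(b). For the first, $\sum_ia_i(u)b_i(v)\le1$ because all terms are nonnegative and add up to $\mu\mu^\top$. If $u\simeq v$, the sum is $0$ because $M(x_i,y_i)=0$ for all $i$. The algorithm consists of constantly many polynomial-time steps.
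\end{proof}

\section{From rectangles to an additive approximation}\label{sec:additive}

In this section we compare a distribution $\mu$ with the unknown optimum $\sigma$ through constantly many numbers, and obtain the following result.

\begin{theorem}[additive scheme]\label{thm:additive}
For every fixed $\eps>0$, a set $S$ of $k$ vertices with $e(S)\ge\OPT-10\eps k^2$ can be computed in deterministic polynomial time on $\cG$.
\end{theorem}

A \emph{test} is a function $g:V\to[0,1]$. A distribution $\mu$ \emph{passes $g$ with tolerance $\theta$} if $|\mu(g)-\sigma(g)|\le\theta$. The algorithm cannot check this condition, but it can list all ways in which it might fail.

\begin{lemma}[enumeration]\label{lem:enumerate}
Let $\theta\in(0,1]$ be rational, and let $\cT$ be a rule that assigns to every distribution $\mu$ a set $\cT(\mu)$ of at most $q$ tests. Without knowing $\sigma$, one can compute a list of $n^{O(\theta^{-2}\log2q)}$ distributions such that some $\mu$ in the list passes all tests in $\cT(\mu)$ with tolerance $\theta$. Each entry costs one evaluation of $\cT$ and polynomial additional time.
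\end{lemma}

\begin{proof}
Put $\zeta=\theta/3$. We build a tree of depth $\lceil\zeta^{-2}\rceil\lceil\log_2n\rceil$ whose nodes carry positive vectors $w$, and list the distributions $\mu=w/w(V)$. The root carries the all-ones vector. A node has one child for every $g$ with $g\in\cT(\mu)$ or $1-g\in\cT(\mu)$. This child carries $w'(v)=w(v)(1-\zeta\hat g(v))$, where $\hat g$ is $g$ rounded down to multiples of $\zeta$. The rounding keeps all bit lengths polynomial, and the tree has the claimed size.

The relative entropy $\Phi(\mu)=\sum_{v:\sigma(v)>0}\sigma(v)\ln(\sigma(v)/\mu(v))$ is nonnegative, and it is at most $\ln n$ at the root. Suppose that $\mu$ fails one of its tests. Then the function $g$ of some child $\mu'$ satisfies $\mu(g)-\sigma(g)>3\zeta$, and so $\mu(\hat g)-\sigma(\hat g)>2\zeta$. As $-z-z^2\le\ln(1-z)\le-z$ for $0\le z\le\frac12$,
\[
\Phi(\mu')-\Phi(\mu)=\ln\bigl(1-\zeta\mu(\hat g)\bigr)-\sum_v\sigma(v)\ln\bigl(1-\zeta\hat g(v)\bigr)\le-\zeta\mu(\hat g)+\zeta\sigma(\hat g)+\zeta^2<-\zeta^2 .
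\]
Following such children from the root, we reach a node that passes all its tests within $\zeta^{-2}\ln n$ steps.
\end{proof}

\paragraph*{Non-edges at a small set.}
For $U\subseteq V$ and $W=V\setminus U$, define $N_U(u,v)=\frac12N(u,v)$ if $u,v\in U$, $N_U(u,v)=N(u,v)$ if $u\in U$ and $v\in W$, and $N_U(u,v)=0$ if $u\in W$. Then every vector $x$ satisfies
\begin{equation}\label{eq:split}
N(x,x)=2N_U(x,x)+N(x_W,x_W).
\end{equation}
A \emph{$t$-sample} is an average $\tau$ of $t$ unit vectors, with repetitions allowed. There are at most $n^t$ of them. The \emph{basic tests} of $(U,\tau,\mu)$ are the three functions
\[
v\mapsto\one[\mu(v)>1/k],\qquad v\mapsto N_U(v,\tau),\qquad v\mapsto N_U(\mu,v).
\]

\begin{lemma}[sampling]\label{lem:sample}
If $t\ge1$ and $|U|\le\eps k\sqrt t$, there is a $t$-sample $\tau$ with the following property. Every distribution $\mu$ that passes the basic tests of $(U,\tau,\mu)$ with tolerance $\eps$ satisfies $\ex(\mu)\le\eps$ and $N_U(\mu,\mu)\le N_U(\sigma,\sigma)+5\eps$.
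\end{lemma}

\begin{proof}
Put $p(u)=N_U(u,\sigma)$ and $\tilde p(u)=N_U(u,\tau)$. Both vanish outside $U$. Draw the $t$ vertices of $\tau$ independently from $\sigma$. Then $\tilde p(u)$ has mean $p(u)$ and variance at most $1/t$, so the expectation of $|p(u)-\tilde p(u)|$ is at most $1/\sqrt t$. Hence we can fix $\tau$ with $\sum_u|p(u)-\tilde p(u)|\le|U|/\sqrt t\le\eps k$.

Let $\mu$ pass the basic tests, and let $D=\{v:\mu(v)>1/k\}$. Since $\sigma$ has entries at most $1/k$, the first test gives $\ex(\mu)=\mu(D)-|D|/k\le\mu(D)-\sigma(D)\le\eps$. Consequently $\mu(|p-\tilde p|)\le2\eps$, while $\sigma(|p-\tilde p|)\le\eps$. Using the third test and then the second, we get
\[
N_U(\mu,\mu)\le N_U(\mu,\sigma)+\eps=\mu(p)+\eps\le\mu(\tilde p)+3\eps\le\sigma(\tilde p)+4\eps\le\sigma(p)+5\eps,
\]
and $\sigma(p)=N_U(\sigma,\sigma)$.
\end{proof}

\paragraph*{The algorithm.}
Take $\delta$ and $r$ from \Cref{thm:cover}, and put $\theta=\eps/r$ and $t=\lceil1/(\delta\eps^3)\rceil^2$. For a set $U$ and a distribution $\mu$, the \emph{heavy} and the \emph{light} vertices are
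\[
Y=\{v\notin U:\ \mu(v)>\delta\eps/k\},\qquad L=V\setminus(U\cup Y).
\]
For a $t$-sample $\tau$, the rule $\cT_{U,\tau}(\mu)$ is evaluated as follows. If $\mu(L)<\eps$, let all functions $a_i,b_i$ be zero. Otherwise apply \Cref{thm:cover} to $\mu|L$. In outcome~(a), the whole algorithm stops and returns $S(\nu)$. In outcome~(b), set the functions $a_i,b_i$ to zero outside $L$. Unless the algorithm has stopped, we now have
\begin{equation}\label{eq:cover}
N(\mu_L,\mu_L)\le\sum_{i=1}^r\mu(a_i)\mu(b_i)+\eps\qquad\text{and}\qquad\sum_{i=1}^r\sigma(a_i)\sigma(b_i)\le N(\sigma_L,\sigma_L).
\end{equation}
For $\mu(L)\ge\eps$, the first inequality is the guarantee for $\mu|L$ multiplied by $\mu(L)^2\le1$, and the second follows from the entrywise bound. The set $\cT_{U,\tau}(\mu)$ consists of these $2r$ functions, the indicator function of $Y$, and the basic tests of $(U,\tau,\mu)$.

The algorithm is recursive and starts with the call $(\emptyset,1)$. A call $(U,j)$ computes, for every $t$-sample $\tau$, the list of \Cref{lem:enumerate} for $\cT_{U,\tau}$ and $\theta$. For every $\mu$ in every list it records $S(\mu)$ and, if $j<1/\eps$, makes the call $(U\cup Y,j+1)$. At the end, the best recorded set is returned.

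\begin{proof}[Proof of \Cref{thm:additive}]
The recursion has depth $1/\eps$, and each call has polynomially many children, so the running time is polynomial. Suppose that the algorithm stops early. Then $\mu|L$ has entries at most $\delta/k$, so $\ex(\nu)=0$. As $N(\nu,\nu)\le\eps$, \Cref{lem:round} gives $e(S(\nu))\ge\OPT-\eps k^2/2$.

Now assume that it does not stop early. Every heavy set has at most $k/(\delta\eps)$ vertices, so every call satisfies $|U|\le k/(\delta\eps^2)\le\eps k\sqrt t$. We follow one path of calls. In each call, take the sample $\tau$ of \Cref{lem:sample} and a distribution $\mu$ in its list that passes all tests in $\cT_{U,\tau}(\mu)$ with tolerance $\theta\le\eps$, and descend to the corresponding child. The $1/\eps$ heavy sets along this path are pairwise disjoint. Hence $\sigma(Y)\le\eps$ in one of the calls. Fix this call and its $\mu$.

The test for $Y$ gives $\mu(Y)\le2\eps$. The tests $a_i,b_i$ give $\mu(a_i)\mu(b_i)\le\sigma(a_i)\sigma(b_i)+2\theta$. With $W=Y\cup L$, it follows from \eqref{eq:cover} that
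\[
N(\mu_W,\mu_W)\le2\mu(Y)+N(\mu_L,\mu_L)\le4\eps+\eps+2r\theta+N(\sigma_L,\sigma_L)\le N(\sigma_W,\sigma_W)+7\eps .
\]
By \Cref{lem:sample} and \eqref{eq:split}, we obtain $\ex(\mu)\le\eps$ and $N(\mu,\mu)\le N(\sigma,\sigma)+17\eps$. \Cref{lem:round} shows that the recorded set $S(\mu)$ has at least $\OPT-\frac{19}2\eps k^2$ edges.
\end{proof}

\section{From additive error to an approximation scheme}\label{sec:ptas}

\Cref{thm:additive} says nothing when $\OPT$ is much smaller than $k^2$. For this case we cut a part of the graph into small overlapping pieces, in the manner of Frederickson~\cite{frederickson}.

\begin{lemma}[pieces]\label{lem:pieces}
For every $\eps\in(0,1]$ there is an integer $K\ge2$ with $K=O(\eps^{-1/\gamma})$ and the following property. Let $\lambda\ge\frac12$, and let $R\subseteq V$ be a nonempty set with $e(Z)\le\lambda|Z|$ for all $Z\subseteq R$. Then one can compute in polynomial time nonempty \emph{pieces} $Z_1,\dots,Z_q$ with union $R$ such that every edge of $G[R]$ lies inside a piece, $|Z_i|\le K\lambda$ for all $i$, and $\sum_i|Z_i|\le(1+\eps)|R|$.
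\end{lemma}

\begin{proof}
Let $K\ge2$ be the least integer with $CK^{-\gamma}\sum_{j\ge0}(3/4)^{\gamma j}\le\eps/12$. Starting from $R$, split every set $Z$ with $|Z|>K\lambda\ge1$ into $A\cup X$ and $B\cup X$, where $A,X,B$ is the partition of $G[Z]$ from \Cref{def:separable}. No vertex or edge is lost. We have $|X|/|Z|\le C(\lambda/|Z|)^\gamma\le1/12$, so both children have between $|Z|/3$ and $3|Z|/4$ vertices. The leaves of the recursion are the pieces.

The sizes of the two children of $Z$ add up to $(1+|X|/|Z|)|Z|$. By induction, $\sum_i|Z_i|/|R|$ is at most the largest product of these factors $1+|X|/|Z|$ along a path from the root to a leaf. The split sets on such a path, numbered $j=0,1,\dots$ from the bottom, have more than $(4/3)^jK\lambda$ vertices. The product is therefore at most $\exp\bigl(CK^{-\gamma}\sum_j(3/4)^{\gamma j}\bigr)\le1+\eps$. In particular there are at most $2|R|$ leaves, which bounds the running time.
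\end{proof}

\paragraph*{Layers.}
Delete all isolated vertices. If at most $k$ vertices remain, any $k$-set containing them is optimal. Otherwise $\OPT$ is unchanged, so we assume that $k<n$ and that no vertex is isolated.

Let $P_0=\emptyset$. For $i=1,2,\dots$, let the layer $R_i$ be a nonempty set $R\subseteq V\setminus P_{i-1}$ that maximizes
\[
\frac{e(P_{i-1}\cup R)-e(P_{i-1})}{|R|},
\]
let $\lambda_i$ be the maximum, and put $P_i=P_{i-1}\cup R_i$. This is a densest subgraph problem with vertex weights and is solvable in polynomial time~\cite{goldberg}. We have $\lambda_{i+1}\le\lambda_i$, since otherwise $R_i\cup R_{i+1}$ would be better than $R_i$. The candidate $R=V\setminus P_{i-1}$ shows $\lambda_i\ge\frac12$.

Let $j$ be the first index with $|P_j|>k$. Write $P=P_{j-1}$, $\lambda=\lambda_j$ and $\Lambda=e(P)+\lambda(k-|P|)$.

\begin{lemma}\label{lem:upper}
We have $\OPT\le\Lambda$ and $\lambda k\le\Lambda$.
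\end{lemma}

\begin{proof}
Since $e(P)=\sum_{i<j}\lambda_i|R_i|$, we have $\Lambda=\lambda k+\sum_{i<j}(\lambda_i-\lambda)|R_i|\ge\lambda k$. Build an optimal set $S$ by adding $S\cap R_1,\dots,S\cap R_{j-1}$ and then $S\setminus P$. Adding $S\cap R_i$ gains no more edges than adding it to all of $P_{i-1}$, hence at most $\lambda_i|S\cap R_i|$. Likewise the last step gains at most $\lambda|S\setminus P|$. So $e(S)\le\lambda k+\sum_{i<j}(\lambda_i-\lambda)|S\cap R_i|\le\Lambda$.
\end{proof}

\begin{lemma}[small pieces or a dense optimum]\label{lem:reduction}
Let $K$ be as in \Cref{lem:pieces}.
\begin{enumerate}[(i)]
\item If $K\lambda\le\eps k$, a set of $k$ vertices with at least $(1-2\eps)\OPT$ edges can be computed in polynomial time.
\item If $K\lambda>\eps k$, then $\OPT\ge\eps^2k^2/(2K^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of the layers, \Cref{lem:pieces} applies to every $R_i$ with the parameter $\lambda_i$.

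For~(i), cut $R_j$ into pieces. Assign each of the $\lambda|R_j|$ edges of $G[P_j]$ outside $G[P]$ to one piece that contains all its ends in $R_j$. Sort the pieces by the number of assigned edges per vertex, in nonincreasing order. Take the longest prefix whose sizes sum to some $z\le k-|P|$. This prefix omits a piece because $|R_j|>k-|P|$, so $z>k-|P|-K\lambda$. Over all pieces, the ratio of assigned edges to total size is at least $\lambda/(1+\eps)$, so the prefix is assigned at least $(1-\eps)\lambda z$ edges. Its union with $P$ has at most $k$ vertices, and the number of its edges is at least
\[
e(P)+(1-\eps)\lambda(k-|P|-K\lambda)\;\ge\;(1-\eps)\Lambda-\eps\lambda k\;\ge\;(1-2\eps)\Lambda .
\]
Add arbitrary vertices to reach size $k$, and use \Cref{lem:upper}.

For~(ii), cut $R_1$ into pieces. As $e(R_1)=\lambda_1|R_1|$ and the sizes sum to at most $2|R_1|$, some piece $Z$ has $e(Z)\ge\lambda_1|Z|/2$. Together with $e(Z)\le|Z|^2/2$, this gives $\lambda_1\le|Z|\le K\lambda_1$. If $|Z|\le k$, then $\OPT\ge e(Z)\ge\lambda_1^2/2$, and the claim follows from $\lambda_1\ge\lambda>\eps k/K$. If $|Z|>k$, a uniformly random $k$-subset of $Z$ shows that
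\[
\OPT\;\ge\;e(Z)\,\frac{k(k-1)}{|Z|^2}\;\ge\;\frac{k(k-1)}{2K}\;\ge\;\frac{k^2}{4K}\;\ge\;\frac{\eps^2k^2}{2K^2}.\qedhere
\]
\end{proof}

\begin{theorem}[general approximation scheme]\label{thm:general}
\DkS{} has a deterministic PTAS on every separable class.
\end{theorem}

\begin{proof}
Compute $\lambda$. If $K\lambda\le\eps k$, use \Cref{lem:reduction}(i). Otherwise apply \Cref{thm:additive} with the parameter $\eps^3/(20K^2)$. By \Cref{lem:reduction}(ii), its error is at most $\eps\,\OPT$. In both cases the solution has at least $(1-2\eps)\OPT$ edges.
\end{proof}

\section{Induced minors and balls}\label{sec:classes}

It remains to check \Cref{def:separable} for the classes of \Cref{thm:ptas,thm:balls}.

\paragraph*{Induced-minor-free graphs.}
Let $K_h^{(1)}$ be the complete graph $K_h$ with every edge subdivided once, and let $\cG_h$ be the class of $K_h^{(1)}$-induced-minor-free graphs. We use the following result.

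\begin{theorem}[Davies, Rz\k{a}\.zewski, Spalding-Jamieson and Walczak~{\cite[Theorem~1.3]{drsw}}]\label{thm:separator}
For every $h$ there are a constant $C$ and a deterministic polynomial-time algorithm that, given $G\in\cG_h$ with $n\ge2$ vertices and $m$ edges, finds at most $C\sqrt m$ vertices whose removal leaves no component with more than $2n/3$ vertices.
\end{theorem}

\begin{lemma}\label{lem:blowup}
The class $\cG_h$ is closed under blow-ups.
\end{lemma}

\begin{proof}
Let $G^*$ be a blow-up of $G$ with map $\varphi$, and suppose that $K_h^{(1)}$ is an induced minor of $G^*$. Then $G^*$ has a \emph{model}: disjoint nonempty connected sets $D_i$ and $D_{ij}$, for the vertices and the edges of $K_h$, such that $D_{ij}$ has an edge to $D_i$ and to $D_j$ and all other pairs of sets are anticomplete.

The map $\varphi$ sends connected sets to connected sets and anticomplete pairs to anticomplete pairs. For every edge $ij$, take a shortest path from $\varphi(D_i)$ to $\varphi(D_j)$ inside the connected set $\varphi(D_i\cup D_{ij}\cup D_j)$. Its interior is nonempty, because $\varphi(D_i)$ and $\varphi(D_j)$ are anticomplete, and it lies in $\varphi(D_{ij})\setminus(\varphi(D_i)\cup\varphi(D_j))$. These interiors and the sets $\varphi(D_i)$ form a model of $K_h^{(1)}$ in $G$.
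\end{proof}

\begin{proof}[Proof of \Cref{thm:ptas}]
Let $h=|V(H)|$. We obtain $H$ from $K_h^{(1)}$ by deleting the subdivision vertices of the non-edges of $H$ and contracting each of the others into a neighbour. So every $H$-induced-minor-free graph belongs to $\cG_h$. By \Cref{thm:separator} and \Cref{lem:blowup}, this class is separable with $\gamma=\frac12$, and \Cref{thm:general} applies.
\end{proof}

\paragraph*{Ball graphs.}
Repeating and omitting balls realizes every blow-up. \Cref{app:balls} constructs the separators, with $\gamma=1/(d+2)$. Hence \Cref{thm:balls} follows from \Cref{thm:general} as well.

\section{Hardness on chordal graphs}\label{sec:hardness}

We prove \Cref{thm:chordal}(b) by a reduction from $t$-Clique. This problem is W[1]-hard, and under ETH it has no algorithm with running time $g(t)\,n^{o(t)}$~\cite{chkx}. Let $\Gamma$ be an instance with $t\ge3$ and at least $T=\binom t2$ edges.

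\paragraph*{The construction.}
Choose a prime $Q$ with $t(t+1)\le Q\le2t(t+1)$, and the least $d$ such that $\ell=Q^d\ge|V(\Gamma)|$. Identify the vertices of $\Gamma$ with distinct vectors of $\mathbb{F}_Q^d$. The graph $G$ has a \emph{central clique} $D=\mathbb{F}_Q^d\times\mathbb{F}_Q$ of size $\kappa=Q\ell$. A vertex $v$ of $\Gamma$ is represented by
\[
W_v=\bigl\{(y,\langle v,y\rangle):\ y\in\mathbb{F}_Q^d\bigr\}\subseteq D .
\]
Then $|W_v|=\ell$, and $|W_u\cap W_v|=\ell/Q$ for $u\ne v$. Hence the union of $t$ of these sets has at most $t\ell$ elements, whereas the union of $t+1$ of them has at least
\begin{equation}\label{eq:union}
(t+1)\ell-\binom{t+1}2\frac\ell Q\;\ge\;\Bigl(t+\frac12\Bigr)\ell .
\end{equation}
For every edge $a=uv$ of $\Gamma$, add a \emph{pendant clique} $C_a$ of $s=32Q\kappa$ new vertices, each adjacent to all of $W_a=W_u\cup W_v$. Note that $s\ell=32\kappa^2$ and that all sets $W_a$ have the same size $w=2\ell-\ell/Q$.

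The neighbourhood of every pendant vertex is a clique, so such a vertex lies on no induced cycle of length at least four. As $D$ is a clique, $G$ is chordal. Its size is polynomial in $|V(\Gamma)|$. Put
\[
k=Ts+t\ell,\qquad Z=T\Bigl(\binom s2+sw\Bigr)\le Ts^2 .
\]
For any $T$ pendant cliques, exactly $Z$ edges of $G$ have an end in one of them.

\begin{lemma}[gap]\label{lem:gap}
If $\Gamma$ has a $t$-clique, then $\OPT\ge Z$. Otherwise $\OPT\le Z-2\kappa^2$.
\end{lemma}

\begin{proof}
Given a $t$-clique, select the sets $C_a$ for its edges and $W_v$ for its vertices. These are at most $k$ vertices, and they induce at least $Z$ edges.

Suppose that there is no $t$-clique. Let $S$ be optimal, $B=S\cap D$ and $x_a=|S\cap C_a|$. Then
\[
e(S)=\binom{|B|}2+\sum_a\Bigl(\binom{x_a}2+x_a|W_a\cap B|\Bigr),
\]
which is convex in $(x_a)_a$ for fixed $B$. If two pendant cliques are partly selected, we can therefore move selected vertices between them until one is empty or full, without loss. So assume that at most one $x_a$ differs from $0$ and $s$.

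Let $E'$ consist of $T$ edges with the largest values $x_a$. Since $\sum_ax_a\le Ts+t\ell$ and $t\ell\le\kappa<s$, the other pendant cliques contain at most $\kappa$ selected vertices in total. Together with $B$ these induce at most $\binom{2\kappa}2\le2\kappa^2$ edges. Every other edge of $G[S]$ is one of the $Z$ edges with an end in $\bigcup_{a\in E'}C_a$. It suffices to show that $G[S]$ misses at least $s\ell/8=4\kappa^2$ of those.

\emph{Case $|B|\le(t+\frac14)\ell$.} The edges of $E'$ have at least $t+1$ ends, as they do not form a $t$-clique. By \eqref{eq:union}, at least $\ell/4$ vertices of $\bigcup_{a\in E'}W_a$ are not selected. Each has at least $s$ edges to the pendant cliques of $E'$, so at least $s\ell/4$ edges are missed.

\emph{Case $|B|>(t+\frac14)\ell$.} Then $\sum_ax_a<Ts-\ell/4$, so at least $\ell/4$ vertices of $\bigcup_{a\in E'}C_a$ are not selected. Each has degree $s-1+w\ge s$, so at least $s\ell/8$ edges are missed.
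\end{proof}

\begin{proof}[Proof of \Cref{thm:chordal}(b)]
Let $\eps=1/(1024\,TQ^2)$. Then $\eps Z\le\eps Ts^2=\kappa^2$, so by \Cref{lem:gap} a $(1-\eps)$-approximation decides whether $\Gamma$ has a $t$-clique. As $1/\eps=\Theta(t^6)$, the two running times in the theorem would solve $t$-Clique in time $g'(t)|V(\Gamma)|^{O(1)}$ and $g'(t)|V(\Gamma)|^{o(t)}$, respectively, for a computable $g'$.
\end{proof}

\section{A faster algorithm for chordal graphs}\label{sec:fast}

In a chordal graph, a set $U$ that meets almost all edges of the optimum can be guessed directly, and no rectangles are needed.

\begin{proof}[Proof of \Cref{thm:chordal}(a)]
Chordal graphs belong to $\cG_4$, so $K=O(\eps^{-2})$ in \Cref{lem:pieces}. By the proof of \Cref{thm:general}, it suffices to achieve the additive error $10\eps k^2$ in time $n^{\mathrm{poly}(1/\eps)}$.

Compute a perfect elimination order~\cite{rtl}, that is, an order in which every vertex $u$ forms a clique $D(u)$ with its later neighbours. If some $D(u)$ has at least $k$ vertices, any $k$ of them are optimal. So assume $|D(u)|<k$ for all $u$.

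Draw $q=1/\eps$ vertices $u_1,\dots,u_q$ independently from $\sigma$, and let $U=D(u_1)\cup\dots\cup D(u_q)$ and $W=V\setminus U$. With $p_v=\sigma(\{u:v\in D(u)\})$, a vertex $v$ lies in $W$ with probability $(1-p_v)^q$. Since $u\simeq v$ implies $v\in D(u)$ or $u\in D(v)$, we have $M(\sigma_W,\sigma_W)\le2\sum_{v\in W}\sigma(v)p_v$. The expectation of the right-hand side is at most $2\max_{0\le p\le1}p(1-p)^q\le1/q$. Hence some choice satisfies $M(\sigma_W,\sigma_W)\le\eps$, and always $|U|\le k/\eps$.

The algorithm tries all $n^q$ choices and all $t$-samples $\tau$ with $t=\eps^{-4}$. It applies \Cref{lem:enumerate} with tolerance $\eps$ to four tests, namely the basic tests of $(U,\tau,\mu)$ and the indicator function of $W$, and returns the best set $S(\mu)$. This takes time $n^{O(\eps^{-4})}$. For the choice of $U$ above, the sample of \Cref{lem:sample} and a distribution $\mu$ that passes its tests,
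\[
N(\mu_W,\mu_W)\le\mu(W)^2\le\sigma(W)^2+2\eps=N(\sigma_W,\sigma_W)+M(\sigma_W,\sigma_W)+2\eps\le N(\sigma_W,\sigma_W)+3\eps .
\]
By \Cref{lem:sample} and \eqref{eq:split}, $\ex(\mu)\le\eps$ and $N(\mu,\mu)\le N(\sigma,\sigma)+13\eps$. \Cref{lem:round} completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We do not know whether the running time $n^{\mathrm{poly}(1/\eps)}$ is attainable for every excluded induced minor, or even for string graphs. The obstacle in our proof is the number of rectangles in \Cref{thm:cover}. It would also be interesting to allow vertex costs, and to treat hereditary classes with separators of size $O(m^b)$ for $\frac12<b<1$, where the bound is trivial for graphs of small constant density. Arbitrary edge weights cannot be allowed, since weighted complete graphs encode all instances.

\paragraph*{Use of generative AI.}
This paper, including its proofs, was written by an AI model.

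\appendix
\section{Separators for ball graphs}\label{app:balls}

Separators for balls are due to Miller, Teng, Thurston and Vavasis~\cite{mttv}. We derive the form required by \Cref{def:separable} with the argument by concentric cubes of Smith and Wormald~\cite{smith-wormald}. Let $\gamma=1/(d+2)$ and $c=5^{-d}/2$. Implicit constants depend on $d$, and centers are counted with multiplicity.

It suffices to find a set $X$ of $O(n(m/n^2)^\gamma)$ balls such that every component of $G-X$ has at most $(1-c)n$ vertices. Repeating this on the largest component constantly often then leaves no component with more than $2n/3$ vertices. If $m<n/6$, every component has at most $m+1\le2n/3$ vertices and $X=\emptyset$ works. So assume $n\le6m$.

\paragraph*{The cubes.}
Let $Q(z,\rho)$ be the closed axis-parallel cube with center $z$ and side length $2\rho$. Choose $z$ among the centers of the balls, and $\rho\ge0$ as small as possible, such that $Q(z,\rho)$ contains at least $cn$ centers. If $\rho=0$, let $X$ consist of the balls with center $z$. They form a clique, so $cn\le|X|=O(\sqrt m)$, which is small enough.

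Let $\rho>0$. The cube $Q(z,2\rho)$ is a union of $5^d$ cubes of side length $4\rho/5$. By the choice of $\rho$, each contains fewer than $cn$ centers, so $Q(z,2\rho)$ contains at most $n/2$. Put $q=\lceil(n^2/m)^\gamma\rceil$. For $1\le j\le q$, let $X_j$ consist of the balls that meet the boundary of $Q(z,\rho+j\rho/q)$. A component of $G-X_j$ lies inside this cube and has at most $n/2$ vertices, or lies outside and has at most $(1-c)n$. We take a smallest $X_j$, which can be found with rational arithmetic.

\paragraph*{Size.}
A ball of radius less than $\rho/q$ lies in at most two sets $X_j$, so some $X_j$ contains at most $2n/q$ such balls. Every other ball of $X_j$ contains a ball of radius $\rho/q$ that meets $Q(z,2\rho)$ and hence lies in $Q(z,4\rho)$. A grid of $p=O(q^d)$ points pierces all these balls, so they can be partitioned into at most $p$ cliques. The sizes $s_i$ of the cliques satisfy $\sum_i(s_i-1)^2\le2m$, and the Cauchy--Schwarz inequality gives $\sum_is_i\le p+\sqrt{2pm}$. Since $q^{d+2}=O(n^2/m)$ and $n\le6m$, we have $p=O(m)$ and $pm=O(n^2/q^2)$. Hence $|X_j|=O(n/q)=O(n(m/n^2)^\gamma)$. \qed

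\end{document}
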